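\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\dd}{\mathsf d}
\newcommand{\M}{\mathsf M}
\newcommand{\hk}{\mathsf p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
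\allowdisplaybreaks

\title{Fluctuation of interfaces moving by mean curvature\\ in Glauber-Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber-Kawasaki dynamics on a discrete torus of size $N$ in any dimension $d\ge2$. The Glauber part is bistable, balanced and sped up by a factor $K$ with $1\ll K\le N^{1-\delta}$. The interface between the two phases follows an arbitrary smooth mean curvature flow. We prove that its fluctuation is of size $N^{-d/2}K^{1/4}$ and converges to the solution of the linearized Kawasaki-Ohta equation, an SPDE on the moving hypersurface driven by a space-time white noise. This was known only for a flat and immobile interface, with $d\le2$ and $K=O(\sqrt{\log N})$. For $d=2$ our range contains $K=N^{4/5}$, where a cubic SPDE was predicted heuristically. We find that the limit for the particle system is still linear there.
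\end{abstract}

\section{Introduction}

Kawasaki and Ohta \cite{KO} predicted that the normal velocity of an interface between two equally stable phases is its mean curvature plus a weak noise, white in time and along the interface. If the interface is written as a small normal displacement $\psi$ of a mean curvature flow $\Ga_t$, the first order part of their law is
\begin{equation}\label{eq:KO}
D_t\psi=\De_{\Ga_t}\psi+|A|^2\psi+\sigma\dot W\quad\text{on }\Ga_t .
\end{equation}
Here $D_t$ is the time derivative along the normal trajectories and $A$ is the second fundamental form. Random interface motions were derived from stochastic Allen-Cahn equations in one dimension in \cite{F95}, and in higher dimensions for spatially constant noises in \cite{F99}, \cite{We}. See \cite{WZ} for the Kawasaki-Ohta equation with a regularized noise.

At the microscopic level, the basic model is the Glauber-Kawasaki dynamics of \cite{DFL}. Particles are stirred at rate $N^2$, and created or annihilated at a rate of order $K$. The convergence of the interface to the mean curvature flow was proved in \cite{Bo}, \cite{KS}, \cite{FT}. The fluctuation has been studied for a flat and immobile interface. Funaki \cite{F24} proposed an SPDE for the density fluctuation and obtained the stochastic heat equation from its linear part. Funaki, Landim and Sethuraman \cite{FLS} proved this limit for the particle system when $d\le2$ and $K=O(\sqrt{\log N})$. Both papers raise the question of what happens when $K$ is a power of $N$. The heuristic argument of \cite{F24} suggests that nonlinear terms can enter from $K=N^{2d/7}$ on, and that a cubic term appears in the limit at $K=N^{2d/5}$.

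In this paper we derive \eqref{eq:KO} from the particle system. The interface is any smooth mean curvature flow, the dimension is any $d\ge2$, and $K$ may diverge at any speed up to $N^{1-\delta}$. The flip rates are general reflection symmetric local functions and need not be attractive. The results are stated in Section \ref{sec:2}.

There are two obstacles. A Gronwall argument loses a factor $e^{CK}$ or more, which forces $K$ to be logarithmic in $N$. Also, the relative entropy method gives non-equilibrium fluctuations only for $d\le3$, even without an interface; see \cite{JM}, \cite{LS}. We do not use entropy. We transport the observable backward along a lattice Allen-Cahn flow, in time steps of length about $1/K$. Each step makes a relative error of about $K/N^2$, so that the total relative error is about $K^2/N^2$. This error is again an observable of the same kind, and the procedure can be repeated until the remainder is negligible.

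Section \ref{sec:3} introduces the stretched variables and states the stability of the moving transition layer. The point is that the derivatives of the flow, of every order, grow at most logarithmically over the whole time interval. This is proved in Appendix \ref{app}. Section \ref{sec:4} compares the particle system with the flow over one step. Section \ref{sec:5} shows that the layer keeps its shape. The Gaussian limit is proved in Section \ref{sec:6}, and Section \ref{sec:7} returns to the question of nonlinear limits.

Several ideas come from earlier work. Expansions obtained by repeated composition with the limiting flow were developed for mean-field diffusions in \cite{CST}; see \cite{JT}, \cite{Du} for related approaches to mean-field fluctuations. The identity \eqref{eq:gen} is a form of the computation behind the $v$-functions of \cite{DP}. Lemma \ref{lem:P} uses the method of Bakry and \'Emery \cite{BE}; see \cite{CCR} for concentration in the exclusion process. In the appendix we combine the approximate solutions of \cite{dMS} with a modulation of the phase, as in the stability theory of planar fronts \cite{Ka}, \cite{RW}.

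\section{Particle system and density fluctuation}\label{sec:2}

\subsection{Setting}

Let $d\ge2$ and $\T_N^d=(\Z/N\Z)^d$. Let $c_0>0$ be a function on $\{0,1\}^{\Z^d}$ which depends only on $\{\eta_p;|p|_\infty\le r_0\}$, $r_0\ge1$, and is invariant under $(\eta_p)\mapsto(\eta_{-p})$. Its translate to $p$ is denoted by $c_p$. The process $\eta^N(t)$ on $\{0,1\}^{\T_N^d}$ has the generator $N^2L_K+KL_G$, where
$$
L_KG(\eta)=\sum_{e}\{G(\eta^{e})-G(\eta)\},\qquad
L_GG(\eta)=\sum_pc_p(\eta)\{G(\eta^p)-G(\eta)\}.
$$
Here $e$ runs over the unoriented nearest neighbor bonds, $\eta^e$ is obtained by exchanging the values at the ends of $e$, and $\eta^p$ by flipping the value at $p$. We assume, for some $\delta>0$,
\begin{equation}\label{eq:K}
K=K(N)\to\infty,\qquad K\le N^{1-\delta}.
\end{equation}

Let $\nu_\rho$ be the Bernoulli measure with density $\rho$, and set
$$
f(\rho)=E^{\nu_\rho}[(1-2\eta_0)c_0],\qquad \lan c_0\ran(\rho)=E^{\nu_\rho}[c_0].
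$$
Note that $f(0)>0>f(1)$. We assume that $f$ has exactly three zeros $\rho_-<\rho_*<\rho_+$ in $[0,1]$, that $f'(\rho_\pm)<0$, and that $\int_{\rho_-}^{\rho_+}f\,d\rho=0$. Let $U$ be the increasing solution of
$$
U''+f(U)=0,\qquad U(\pm\infty)=\rho_\pm,\qquad \int_\R zU'(z)^2dz=0 .
$$
The last condition fixes the translation. With $\|U'\|=\|U'\|_{L^2(\R)}$, we set
\begin{equation}\label{eq:sigma}
\sigma^2=\|U'\|^{-4}\int_\R\big\{2U(1-U)(U'')^2+\lan c_0\ran(U)(U')^2\big\}dz .
\end{equation}

\subsection{Moving interface and the SPDE}

Let $\Ga_t=\partial\Omega_t\subset\T^d$, $t\in[0,T]$, be a smooth family of closed embedded hypersurfaces moving by mean curvature. They need not be connected. The flow extends smoothly to some $T_1>T$. Fix a small $\varrho>0$ and a smooth function $\dd(t,x)$ which equals the signed distance from $\Ga_t$, positive in $\Omega_t$, within distance $\varrho$ of $\Ga_t$, and satisfies $|\dd|>\varrho$ elsewhere. The law of motion is $\partial_t\dd=\De\dd$ on $\Ga_t$. Let $\kappa_i$ be the tangential eigenvalues of $\nabla^2\dd$ on $\Ga_t$, $H=\sum\kappa_i$ and $|A|^2=\sum\kappa_i^2$.

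The law of $\eta^N(0)$ is the product measure with means $u_0^K(p/N)$. We assume that $u_0^K:\T^d\to[0,1]$ is smooth and, for some $C,\alpha>0$,
\begin{equation}\label{eq:init}
\|u_0^K-U(\sqrt K\dd(0,\cdot))\|_{L^\infty}\le CK^{-\alpha},\qquad
\|\nabla^ju_0^K\|_{L^\infty}\le CK^{j/2},\quad j\le4 .
\end{equation}

Let $W$ be a Gaussian white noise on $\{(t,y);y\in\Ga_t\}$ with respect to $dt\,dS_t(y)$, where $dS_t$ is the surface measure. Since $D_t\,dS_t=-H^2dS_t$, the equation dual to \eqref{eq:KO} is
\begin{equation}\label{eq:dual}
D_sg+\De_{\Ga_s}g+(|A|^2-H^2)g=0 .
\end{equation}
The solution of \eqref{eq:KO} with $\psi(0)=0$ is the distribution-valued Gaussian process such that
\begin{equation}\label{eq:mild}
\lan\psi(t),g(t)\ran_{\Ga_t}=\sigma\int_0^t\int_{\Ga_s}g(s,y)\,W(dsdy)
\end{equation}
for every smooth solution $g$ of \eqref{eq:dual} on $[0,t]$.

\subsection{Main results}

For $\fa=\fa(z,x)\in C_b^\infty(\R\times\T^d)$, define the fluctuation field
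$$
X_t^N(\fa)=\frac1{N^{d/2}K^{1/4}}\sum_{p\in\T_N^d}
\fa\big(\sqrt K\dd(t,\tfrac pN),\tfrac pN\big)\big(\eta_p^N(t)-E[\eta_p^N(t)]\big),
$$
and set $\hat\fa(x)=\int_\R\fa(z,x)U'(z)dz$. Macroscopic test functions $\fa=\fa(x)$ are allowed, as well as those which resolve the transition layer.

\begin{thm}\label{thm:main}
Assume \eqref{eq:K} and \eqref{eq:init}. For any $t_1,\dots,t_n\in(0,T]$ and $\fa_1,\dots,\fa_n\in C_b^\infty(\R\times\T^d)$, the vector $\{X^N_{t_i}(\fa_i)\}_{i=1}^n$ converges in law, together with its covariance matrix, to $\{\lan\psi(t_i),\hat\fa_i\ran_{\Ga_{t_i}}\}_{i=1}^n$. Here $\psi$ solves \eqref{eq:KO} with $\psi(0)=0$ and $\sigma$ given by \eqref{eq:sigma}.
\end{thm}

The next theorem describes the centering. Let $u^K$ solve $\partial_tu^K=\De u^K+Kf(u^K)$ on $\T^d$ with the initial value $u_0^K$.

\begin{thm}\label{thm:mean}
Under the same assumptions, there is $C$ such that, for large $N$,
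$$
\sup_{1/K\le t\le T}\ \max_{p\in\T_N^d}\big|E[\eta^N_p(t)]-u^K(t,\tfrac pN)\big|\le C(\log N)^CK^2/N^2 .
$$
\end{thm}

In particular, if $\fa$ has compact support and $K\le N^{(8-2d)/5-\delta}$, one may center $X^N_t(\fa)$ by $u^K$, as is done in \cite{FLS}. Indeed, $O(N^dK^{-1/2})$ sites contribute, so the change is $O((\log N)^CN^{d/2-2}K^{5/4})$.

\section{Scaling near the interface}\label{sec:3}

\subsection{Stretching}

Set $R=\sqrt K$ and $h=R/N$. From now on we stretch space by $R$ and time by $R^2$. The process, denoted by $\eta(s)$, lives on $\La=h\Z^d/R\Z^d$. Its generator is $L=h^{-2}L_K+L_G$ and its semigroup is $P_t$. We set $Z(s,x)=R\,\dd(s/R^2,x/R)$. By \eqref{eq:K},
$$
hR\le N^{-\delta},\qquad N^{-1}\le h\le N^{-1/2}.
$$
The norms $\|\cdot\|_p$ and the pairing $\lan\cdot,\cdot\ran$ refer to the counting measure on $\La$. The number of sites in the layer is of order
$$
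\beta^2:=h^{-d}R^{d-1},\qquad\text{and}\qquad \beta R=N^{d/2}K^{1/4}.
$$
In particular $\|e^{-c|Z|}\|_1\le C\beta^2$. Here and below $N$ is large, and $C,c>0$ do not depend on $N$ or on time. They may depend on the number of derivatives being estimated. We write $X\preceq Y$ for $X\le C(\log N)^CY$.

Let $B_x=\{y\in\La;|y-x|_\infty\le r_0h\}$ and $l=|B_x|$. Let $\nabla^h$ and $\De^h$ be the discrete gradient and Laplacian with mesh $h$, and $\hk_t$ the kernel of $e^{t\De^h}$. Since $d\ge2$, the standard random walk estimates give, for $t\le4$,
\begin{equation}\label{eq:hk}
\|\hk_t\|_\infty\le C\ga(t),\qquad\|\nabla^h\hk_t\|_1\le C(h^2+t)^{-1/2},\qquad\text{where }\ \ga(t):=\frac{h^2}{h^2+t}.
\end{equation}

\subsection{Lattice Allen-Cahn flow}

Let $Q=[0,1]^\La$, and let $\nu_u$ be the product measure with means $u\in Q$. For a function $G$ on $Q$ or on $\{0,1\}^\La$, set $\M G(u)=E^{\nu_u}[G]$. This is the multilinear polynomial which agrees with $G$ on $\{0,1\}^\La$. We identify functions of $\eta$ with multilinear polynomials. Thus $P_tG=P_t\M G$ is always multilinear.

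Let $b_x(u)=E^{\nu_u}[(1-2\eta_x)c_x]$, and let $\Phi_t$ be the flow of
\begin{equation}\label{eq:flow}
\partial_tu=\De^hu+b(u).
\end{equation}
It maps $Q$ into $Q$, since the vector field points inward on the boundary.

For $G\in C^\infty(Q)$ we write $\partial_x=\partial/\partial u_x$, $DG=(\partial_xG)_x$ and $m_G(x_1,\dots,x_j)=\sup_Q|\partial_{x_1}\cdots\partial_{x_j}G|$. For $k\ge1$ and $1\le p\le\infty$, set
$$
\|G\|_{k,p}=\|\overline{m_G}\|_p,\qquad\text{where }\ \overline m(x)=\sum_{j=1}^k\sum_{x_2,\dots,x_j}m(x,x_2,\dots,x_j).
$$
A tuple is called \emph{close} if $|x_i-x_{i'}|_\infty\le2r_0h$ for some $i\ne i'$. We define $\|G\|^\circ_{k,p}$ in the same way, keeping only the close tuples. Note that $m_{\M G}\le m_G$. We also set $|G|_0=\sup_Q|G|$ and $|G|_k=|G|_0+\|G\|_{k,1}$. Then $|GG'|_k\le C|G|_k|G'|_k$ and $\overline{m_G}(x)=|\partial_xG|_{k-1}$.

For a finite family $\Psi=(\Psi_y)_y$ of smooth functions on $Q$, set
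$$
[\Psi]_k=\sup_y|\Psi_y|_k+\sup_x\sum_y|\partial_x\Psi_y|_{k-1}.
$$
This bounds both the row sums and the column sums of the matrix $|\partial_x\Psi_y|_{k-1}$. If $\Psi$ maps $Q$ to $Q$, the chain rule and Schur's test give
\begin{equation}\label{eq:chain}
\|G\circ\Psi\|_{k,p}\le C(1+[\Psi]_k)^k\|G\|_{k,p}.
\end{equation}

\begin{lem}\label{lem:short}
For $t\le4$, we have $[\Phi_t]_k\le C$, $[\nabla^h\Phi_t]_k\le C(h^2+t)^{-1/2}$ and $|\partial_x\Phi_{t,y}|_0\le C\ga(t)$.
\end{lem}

\begin{proof}
We use $\Phi_tu=\hk_t*u+\int_0^t\hk_{t-s}*b(\Phi_su)ds$. Since $b$ is a local polynomial, a bound on $\sup_y|\Phi_{s,y}|_{k-1}$ implies $[b\circ\Phi_s]_k\le C(1+[\Phi_s]_k)$. The first claim follows by induction on $k$ and Gronwall's lemma. The second then follows from \eqref{eq:hk}. Finally, the entries of $Db$ are dominated by a convolution kernel of bounded mass. Hence the Duhamel series for $D\Phi_t$ is dominated by the convolution of $\hk_t$ with a kernel of mass at most $e^{Ct}$.
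\end{proof}

\subsection{Stability of the moving layer}\label{sec:3.3}

Let $\cA=-\partial_z^2-f'(U)$, and let $\mathsf P$ be the orthogonal projection to $U'$ in $L^2(\R)$. We use the following classical facts; see \cite{dMS} and Section 5.4 of \cite{He}. All derivatives of $U$ decay exponentially. If $w$ and its derivatives decay exponentially and $\mathsf Pw=0$, then $\cA V=w$ has a solution with the same decay property. Moreover,
\begin{equation}\label{eq:gap}
\|e^{-t\cA}(1-\mathsf P)\|_{L^p(\R)\to L^p(\R)}\le Ce^{-ct},\qquad p=1,\infty .
\end{equation}
By the normalization of $U$, there is such a solution $U_1$ of $\cA U_1=-zU'$.

In the macroscopic tube $\{|\dd|\le\varrho\}$, let $\pi_t$ be the projection to $\Ga_t$. With $\kappa_i$ evaluated at $\pi_tx$, we have $\De\dd=\sum\kappa_i/(1+\kappa_i\dd)$ and $\partial_t\dd=\sum\kappa_i$. Therefore
\begin{equation}\label{eq:a}
(\partial_t-\De)\dd=a\,\dd,\qquad a=\sum\kappa_i^2/(1+\kappa_i\dd).
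\end{equation}
We extend $a$ smoothly to $\T^d$. Let $\zeta$ be a smooth function of $\dd$, equal to $1$ for $|\dd|\le\varrho/3$ and to $0$ for $|\dd|\ge2\varrho/3$.

Fix $t_0\in(0,T]$ and $\fa$. Let $g$ solve \eqref{eq:dual} with $g(t_0)=\hat\fa/\|U'\|^2$, and extend it to the tube by $\tilde g=(g\circ\pi_s)/\prod_i(1+\kappa_i\dd)$. We keep the names $\Ga_t,\pi_t,a,\zeta,\tilde g$ after the stretching. With $t_*=R^2t_0$, define
$$
\bar u(s)=U(Z)+R^{-2}a\,U_1(Z),\qquad q_s=\zeta\tilde g\,U'(Z),\qquad
F(u)=\sum_{x\in\La}\fa\big(Z(t_*,x),\tfrac xR\big)u_x .
$$
Then $\beta R\,X^N_{t_0}(\fa)=F(\eta(t_*))-E[F(\eta(t_*))]$.

Set $\e=(\log R)^{-2}$ and $\mathcal U_s=\{u;\|u-\bar u(s)\|_\infty\le\e\}$. Take $\chi\in C_b^\infty(\R)$ such that $|\chi|\le2$ and $\chi(r)=r$ on $[-1,1]$. We define the truncated flow $\Xi_{s,t}:Q\to Q$ by
$$
\Xi_{s,t}(u)=\Phi_{t-s}\Big(\bar u(s)+\e\chi\big((u-\bar u(s))/\e\big)\Big),
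$$
where $\chi$ acts on each coordinate. It coincides with $\Phi_{t-s}$ on $\mathcal U_s$.

\begin{prop}\label{prop:stab}
The following hold for $0\le s\le t\le T_1R^2$ and $k\ge1$.
\begin{itemize}
\item[\rm(i)] $\|\Phi_{t-s}u-\bar u(t)\|_\infty\le C(\|u-\bar u(s)\|_\infty+R^{-1}+h^2R^2)$ for $u\in\mathcal U_s$.
\item[\rm(ii)] $[\Xi_{s,t}]_k\preceq1$.
\item[\rm(iii)] $\|F\circ\Xi_{s,t_*}\|_{k,1}+\|F\circ\Xi_{s,t_*}\|_{k,2}^2\preceq\beta^2(1+Re^{-c(t_*-s)})$ for $s\le t_*$.
\item[\rm(iv)] $\|D(F\circ\Xi_{s,t_*})(u)-q_s\|_2=o(\beta)$, uniformly in $s\le t_*-R$ and $u\in\mathcal U_s$.
\end{itemize}
For $k=1$, {\rm(ii)} and {\rm(iii)} hold without logarithmic factors.
\end{prop}

The proof is deterministic and is given in Appendix \ref{app}.

\section{Estimates over one time step}\label{sec:4}

In this section $0\le t\le4$. The results hold for all initial configurations.

\subsection{Poincar\'e inequality}

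Set $\nabla_xG(\eta)=G(\eta^x)-G(\eta)$, $\nabla_eG(\eta)=G(\eta^e)-G(\eta)$ and $\cD G=\sum_x(\nabla_xG)^2$. Note that $\cD G\le\|G\|_{1,2}^2$, and that $\cD G(\eta)=\|D\M G(\eta)\|_2^2$. The constant in the next lemma does not depend on the stirring rate.

\begin{lem}\label{lem:P}
If $\eta(0)$ has a product law, possibly a point mass, then
$$
\Var G(\eta(t))\le CE[\cD G(\eta(t))].
$$
Moreover, $\|G(\eta(t))-E[G(\eta(t))]\|_{L^n}\le C_n\|G\|_{1,2}$ for every $n\ge1$.
\end{lem}

\begin{proof}
Let $G_s=P_{t-s}G$, so that $(\partial_s+L)\cD G_s=L\cD G_s-2\sum_x\nabla_xG_s\nabla_xLG_s$. The operation $\cD$ commutes with permutations of the sites. Hence a bond $e$ contributes
$$
h^{-2}\Big\{\cD(G_s+\nabla_eG_s)-\cD G_s-2\sum_x\nabla_xG_s\nabla_x\nabla_eG_s\Big\}=h^{-2}\cD(\nabla_eG_s).
$$
If $e=\{x,y\}$, then $\nabla_eG_s$ vanishes at one of $\eta$ and $\eta^x$. Therefore $\cD(\nabla_eG_s)\ge(\nabla_eG_s)^2$. The Glauber part contributes
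$$
\sum_{x,y}c_y(\nabla_x\nabla_yG_s)^2-2\sum_{x,y}(\nabla_xG_s)(\nabla_xc_y)(\nabla_yG_s+\nabla_x\nabla_yG_s)\ge-C\cD G_s .
$$
Here we used Young's inequality, $\min c_0>0$, and $\nabla_xc_y=0$ for $x\notin B_y$. Thus, evaluating at $\eta(s)$,
$$
\frac d{ds}E[\cD G_s]\ge E\Big[h^{-2}\sum_e(\nabla_eG_s)^2\Big]-CE[\cD G_s].
$$
It follows that both $\sup_sE[\cD G_s]$ and $\int_0^tE[h^{-2}\sum_e(\nabla_eG_s)^2]ds$ are at most $CE[\cD G(\eta(t))]$. On the other hand,
$$
\Var G(\eta(t))=\Var G_0(\eta(0))+\int_0^tE\Big[h^{-2}\sum_e(\nabla_eG_s)^2+\sum_xc_x(\nabla_xG_s)^2\Big]ds,
$$
and $\Var G_0(\eta(0))\le E[\cD G_0]$ by the Efron-Stein inequality. This gives the first claim.

For the second we follow \cite{AS}. If $\|G\|_{1,2}\le1$ and $|\lambda|\le1$, then $\cD(e^{\lambda G/2})\le\lambda^2e^{\lambda G}$. So the moment generating function $\mu$ of $G(\eta(t))-E[G(\eta(t))]$ satisfies $(1-C\lambda^2)\mu(\lambda)\le\mu(\lambda/2)^2$. Iterating, we get $\mu(\lambda)\le2$ for $|\lambda|\le c$.
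\end{proof}

\subsection{Replacement of the particle system by the flow}

\begin{lem}\label{lem:close}
Let $G_t=G\circ\Phi_t$ with $G$ smooth, or $G_t=P_tG$ with $G$ multilinear. Then
$$
\|G_t\|_{k,p}\le C\|G\|_{k,p},\qquad\|G_t\|_{k,p}^\circ\preceq\ga(t)\|G\|_{k,p}.
$$
\end{lem}

\begin{proof}
Write $m_t=m_{G_t}$. In the first case, let $S_t$ be the semigroup of independent walks with generator $\De^h$, acting on tuples. In the second case, $m_t$ is supported on tuples of distinct sites, and we let $S_t$ be the semigroup of the stirring with rate $h^{-2}$. We claim that
\begin{equation}\label{eq:maj}
m_t\le S_tm_0+C\int_0^tS_{t-s}\mathcal Bm_s\,ds,\qquad
\mathcal Bm(x_1,\dots,x_j)=\sum_{I,y}m\big(y,(x_i)_{i\notin I}\big).
\end{equation}
The sum is over nonempty $I\subset\{1,\dots,j\}$ and sites $y$ such that $x_i\in B_y$ for all $i\in I$. In the second case, $y$ is not repeated if it already occurs in $(x_i)_{i\notin I}$.

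In the first case, $\partial_tG_t=\mathcal VG_t$ with $\mathcal V=\sum_y(\De^hu+b(u))_y\partial_y$. Applying $\partial_{x_1}\cdots\partial_{x_j}$, we get an equation with the Markov generator $\mathcal V+\sum_i\De^h_{x_i}$. By Leibniz's rule its source is bounded by $C\mathcal Bm_t$. This gives \eqref{eq:maj}.

In the second case, consider $\nabla_EG_t(\eta)$ as a function of $(E,\eta)$, where $E\subset\La$ and $\nabla_E=\prod_{x\in E}\nabla_x$. Its supremum norm in $\eta$ is $m_t(E)$. The Kawasaki part acts by stirring $E$ and $\eta$ together. For the Glauber part,
$$
\nabla_E(c_y\nabla_yG_t)(\eta)=\sum_{E'\subset E}\nabla_{E'}c_y(\eta)\,(\nabla_{E\setminus E'}\nabla_yG_t)(\eta^{E'}),
$$
where $\eta^{E'}$ is flipped on $E'$. The terms with $E'=\emptyset$ sum to $L_G\nabla_EG_t$. Since $\nabla_y^2=-2\nabla_y$, the others sum to at most $C\mathcal Bm_t$. This gives \eqref{eq:maj} again.

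We have $\overline{S_tm}=\hk_t*\overline m$ and $\overline{\mathcal Bm}(x)\le C\sum_{y\in B_x}\overline m(y)$. The first bound follows by Gronwall's lemma.

For the second, start $j\le k$ particles from $x_1,\dots,x_j$. The probability that they form a close tuple at time $t$, and that one of them is at $x$, is at most $C\ga(t)\sum_i\hk_t(x-x_i)$. For independent walks this is clear from \eqref{eq:hk}. For the stirring, we use Liggett's inequality (\cite{Li}, Proposition VIII.1.7): the probability that given distinct sites are all occupied is at most the product of their occupation probabilities. We apply it to $x$ and the close pair, and then sum over the pair. Since $S_t$ is symmetric, we obtain
$$
\overline{1_{\rm close}S_tm}\le C\ga(t)\,\hk_t*\overline m .
$$
Insert this into \eqref{eq:maj}, and note that $\int_0^t\ga(s)ds\preceq h^2\le C\ga(t)$.
\end{proof}

\begin{lem}\label{lem:repl}
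{\rm(i)} If $G$ is multilinear, then
$$
\|P_tG-G\circ\Phi_t\|_{k,p}\preceq\ga(t)\|G\|_{k+l,p},\qquad|P_tG-G\circ\Phi_t|_0\preceq\ga(t)\|G\|_{l,1}.
$$
{\rm(ii)} If $G$ is smooth, then $\|\M G-G\|_{k,p}\le C\|G\|^\circ_{k+2,p}$ and $|\M G-G|_0\le\|G\|^\circ_{2,1}$.
\end{lem}

\begin{proof}
(i) Write $\partial_E=\prod_{x\in E}\partial_x$. For multilinear $G$ and $e=\{x,y\}$,
$$
G(u^e)-G(u)=(u_y-u_x)(\partial_x-\partial_y)G-(u_x-u_y)^2\partial_x\partial_yG .
$$
By Parseval's identity in $L^2(\nu_u)$,
$$
L_GG(u)=\sum_xE^{\nu_u}[b_x\partial_xG]=\sum_x\sum_{E\subset B_x\setminus\{x\}}\Big(\prod_{y\in E}u_y(1-u_y)\Big)\partial_Eb_x(u)\,\partial_E\partial_xG(u).
$$
Hence
\begin{equation}\label{eq:gen}
LG=\mathcal VG+\mathcal EG,\qquad\mathcal EG=\sum_Ee_E(u)\,\partial_EG ,
\end{equation}
where $|E|\ge2$ and $E$ is contained in some $B_x$. Each $e_E$ is a local polynomial with bounded coefficients, to which $-h^{-2}(u_x-u_y)^2$ is added if $E=\{x,y\}$ is a bond. By Lemma \ref{lem:short}, $[(e_E\circ\Phi_s)_E]_k\le C/(h^2+s)$. Differentiating $(P_{t-s}G)\circ\Phi_s$ in $s$, we get
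$$
P_tG-G\circ\Phi_t=\int_0^t(\mathcal EP_{t-s}G)\circ\Phi_s\,ds .
$$
For $G'=P_{t-s}G$, the quantity $|\partial_x((\mathcal EG')\circ\Phi_s)|_{k-1}$ is at most
$$
C\sum_E|\partial_x(e_E\circ\Phi_s)|_{k-1}|\partial_EG'|_{k-1}
+\frac C{h^2+s}\sum_y|\partial_x\Phi_{s,y}|_{k-1}\sum_E|\partial_y\partial_EG'|_{k-1}.
$$
Every tuple containing $E$ is close. So, by Schur's test and Lemma \ref{lem:close},
$$
\|(\mathcal EG')\circ\Phi_s\|_{k,p}\le\frac C{h^2+s}\|G'\|^\circ_{k+l,p}\preceq\frac{\ga(t-s)}{h^2+s}\|G\|_{k+l,p}.
$$
Likewise $|(\mathcal EG')\circ\Phi_s|_0\le C(h^2+s)^{-1}\|G'\|^\circ_{l,1}$. We conclude by
$$
\int_0^t\frac{\ga(t-s)}{h^2+s}ds=\frac{2h^2}{2h^2+t}\log(1+t/h^2)\preceq\ga(t).
$$

(ii) Order the sites, and let $\M_x$ be the linear interpolation in $u_x$ between $0$ and $1$. Then $\M-1=\sum_x(\prod_{y<x}\M_y)(\M_x-1)$. The operators $\M_y$ do not increase the supremum of any derivative. The error of a linear interpolation on $[0,1]$ and its first derivative are bounded by the supremum of the second derivative. Thus, for a multi-index $\mathbf n=(n_y)$,
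$$
|\partial^{\mathbf n}(\M G-G)|_0\le\sum_x|\partial^{\mathbf n(x)}G|_0,
$$
where $\mathbf n(x)$ is obtained by replacing $n_x$ by $n_x\vee2$. It corresponds to a close tuple, and it arises from a bounded number of pairs $(\mathbf n,x)$. Summing over $\mathbf n$ gives the claim.
\end{proof}

We will combine these lemmas as follows. Let $\tau\in[1,2]$, $r\le4$ and $G=G'+G''\circ\Phi_r$, where $G'$ is multilinear and $G''$ is smooth. Writing $P_\tau G-G\circ\Phi_\tau=(P_\tau\M G-\M G\circ\Phi_\tau)+(\M G-G)\circ\Phi_\tau$, we obtain
\begin{equation}\label{eq:step}
\begin{aligned}
\|P_\tau G-G\circ\Phi_\tau\|_{k,p}&\preceq h^2\|G'\|_{k+l,p}+\ga(r)\|G''\|_{k+l,p},\\
|P_\tau G-G\circ\Phi_\tau|_0&\preceq h^2\|G'\|_{l,1}+\ga(r)\|G''\|_{l,1}.
\end{aligned}
\end{equation}

\section{Rigidity of the transition layer}\label{sec:5}

We say that $\eta$ is \emph{good at time $s$} if $\Phi_r\eta\in\mathcal U_{s+r}$ for all $r\in[h,4]$.

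Given a final time $s\ge1$, we use the step $\tau=s/\lfloor s\rfloor\in[1,2]$. We set $s_n=n\tau$ and $\eta^{(n)}=\eta(s_n)$. Let $\mathcal F_n$ be generated by the process up to time $s_n$, and let $\mathcal F_{-1}$ be trivial. For a function $G$, set
$$
\mm_n[G]=G(\eta^{(n)})-E[G(\eta^{(n)})\,|\,\mathcal F_{n-1}].
$$
By the Markov property, Lemma \ref{lem:P} applies to these martingale differences.

\begin{prop}\label{prop:good}
For every $j$, the probability that $\eta(s)$ is not good at time $s$ is $O(N^{-j})$, uniformly in $s\in\{0\}\cup[1,TR^2]$.
\end{prop}

\begin{proof}
Let $u_0\in Q$ be the initial profile and $u(t)=\Phi_tu_0$. By \eqref{eq:init} and Proposition \ref{prop:stab}(i), $\|u(t)-\bar u(t)\|_\infty\le\e/2$ for $t\le T_1R^2$. There are at most $CN$ steps. So it is enough to bound, for each $m$, the probability that $\eta^{(m)}$ is the first configuration on the grid which is not good.

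Fix $y\in\La$ and $r\in[h,4]$. Set $G_m=\Phi_{r,y}$ and $G_n=(\Xi_{s_{n+1},s_m+r})_y\circ\Phi_\tau$ for $n<m$. If $\eta$ is good at time $s_n$, the truncations are inactive and $G_{n+1}(\Phi_\tau\eta)=G_n(\eta)$. Also $G_0(u_0)=u_y(s_m+r)$. Hence, if $\eta^{(0)},\dots,\eta^{(m-1)}$ are good,
\begin{equation}\label{eq:tele}
\begin{aligned}
G_m(\eta^{(m)})-u_y(s_m+r)={}&\sum_{n=0}^m\mm_n[G_n]+(\M G_0-G_0)(u_0)\\
&+\sum_{n<m}(P_\tau G_{n+1}-G_{n+1}\circ\Phi_\tau)(\eta^{(n)}).
\end{aligned}
\end{equation}
Note that $\ga(r)\le h$. By Proposition \ref{prop:stab}(ii), Lemmas \ref{lem:close}, \ref{lem:repl} and \eqref{eq:step}, the last two terms are $\preceq h^2R^2+h$.

Next, $\|G_n\|_{1,1}\le C$. By Lemma \ref{lem:short}, $\|G_n\|_{1,\infty}$ is at most $Ch^2$ for $n<m$, and at most $Ch$ for $n=m$. So $\sum_n\|G_n\|_{1,2}^2\le C(h^2R^2+h)$. By Lemma \ref{lem:P} and Burkholder's inequality, every moment norm of the right-hand side of \eqref{eq:tele} is $O(N^{-c})$, with $c>0$ depending only on $\delta$. Since $\e\ge(\log N)^{-2}$, it exceeds $\e/4$ in absolute value with probability $O(N^{-j})$ for every $j$. Finally, take a union bound over $y$ and over a mesh of size $N^{-3}$ in $r$. This suffices because $\|\partial_r\Phi_ru\|_\infty\le CN^2$ on $Q$.
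\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Use \eqref{eq:tele} with $r=0$ and $s_m=s$. Now $G_m(u)=u_y$ is multilinear, so the last two terms are $\preceq h^2R^2$. Taking expectations and using Proposition \ref{prop:good}, we get $|E[\eta_y(s)]-u_y(s)|\preceq h^2R^2=K^2/N^2$.

Let $\check u$ be $u^K$ in the stretched variables. It takes values in $[0,1]$. By \eqref{eq:init} and parabolic regularity, its derivatives up to order four are bounded. By \eqref{eq:cons} below, it solves \eqref{eq:flow} up to an error $O(h^2)$. Differentiate $\Phi_{t-s}\check u(s)$ in $s$ and use Proposition \ref{prop:stab}(ii) with $k=1$. We get $\|\check u(t)-u(t)\|_\infty\le Ch^2R^2$ as long as $\check u(s)\in\mathcal U_s$ for $s\le t$. Since $h^2R^2=o(\e)$, this holds up to $TR^2$ by continuity.
\end{proof}

\section{Gaussian fluctuation near the interface}\label{sec:6}

Let $F$, $q_s$, $t_*$ be as in Section \ref{sec:3.3}. We use the grid with final time $t_*=s_{n_*}$.

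\subsection{Expansion of the observable}

Set $F_{0,n_*}=F$ and $F_{0,n}=0$ for $n<n_*$. For $j\ge0$, define recursively
\begin{align*}
&\tilde G_{j,n}=\sum_{m=n}^{n_*}F_{j,m}\circ\Xi_{s_n,s_m},\qquad G_{j,n}=F_{j,n}+\tilde G_{j,n+1}\circ\Phi_\tau,\\
&F_{j+1,n}=\M(P_\tau G_{j,n+1}-G_{j,n+1}\circ\Phi_\tau)\quad(n<n_*),\qquad F_{j+1,n_*}=0 .
\end{align*}
An empty sum is $0$. All $F_{j,n}$ are multilinear.

\begin{lem}\label{lem:exp}
We have $\beta R\,X^N_{t_0}(\fa)=\sum_{n=0}^{n_*}\mm_n[G_{0,n}]+o(\beta R)$ in $L^2$.
\end{lem}

\begin{proof}
By \eqref{eq:step},
$$
\|F_{j+1,n}\|_{k,2}\preceq h^2\big(\|F_{j,n+1}\|_{k+l,2}+\|\tilde G_{j,n+2}\|_{k+l,2}\big).
$$
For $j=0$ we use Proposition \ref{prop:stab}(iii) and $\|F\|_{k,2}^2\le CN^d=C\beta^2R$. For $j\ge1$ we use $\|\tilde G_{j,n}\|_{k,2}\preceq\sum_m\|F_{j,m}\|_{k,2}$, which follows from \eqref{eq:chain} and Proposition \ref{prop:stab}(ii). Since $n_*\le TR^2$, induction on $j$ gives, for all $j,k\ge1$,
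\begin{equation}\label{eq:gain}
\sum_n\|F_{j,n}\|_{k,2}+\max_n\|G_{j,n}\|_{k,2}\preceq(hR)^{2j}\beta .
\end{equation}

If $\eta^{(n)}$ is good, then $G_{j,n+1}(\Phi_\tau\eta^{(n)})=(G_{j,n}-F_{j,n})(\eta^{(n)})$. Therefore
$$
E[G_{j,n+1}(\eta^{(n+1)})\,|\,\mathcal F_n]=(G_{j,n}-F_{j,n}+F_{j+1,n})(\eta^{(n)}).
$$
Set $\Sigma_j=\sum_nF_{j,n}(\eta^{(n)})$. If all $\eta^{(n)}$ are good, summing over $n$ gives $\sum_n\mm_n[G_{j,n}]=\Sigma_j-\Sigma_{j+1}-E[G_{j,0}(\eta^{(0)})]$. On this event, for any fixed $j_*$,
\begin{equation}\label{eq:expansion}
F(\eta(t_*))=\Sigma_0=\text{const}+\sum_{j<j_*}\sum_n\mm_n[G_{j,n}]+\Sigma_{j_*}.
\end{equation}
All terms are bounded by a power of $N$. So, by Proposition \ref{prop:good}, the identity holds on the whole probability space up to $o(1)$ in $L^2$.

For $j\ge1$, by Lemma \ref{lem:P} and \eqref{eq:gain}, the $L^2$-norm of $\sum_n\mm_n[G_{j,n}]$ is $\preceq N^{-2\delta j}\beta R$. The oscillation of $\Sigma_{j_*}$ is at most
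$$
\sum_n\|F_{j_*,n}\|_{1,1}\le N^{d/2}\sum_n\|F_{j_*,n}\|_{1,2}\preceq N^{d/2-2\delta j_*}\beta .
$$
Choose $j_*>d/(4\delta)$ and subtract the expectations in \eqref{eq:expansion}.
\end{proof}

\subsection{Identification of the limit}

Set $\ell_s(u)=\lan q_s,u\ran$ and
$$
V_s(u)=(\partial_s+L)\ell_s(u)=\lan(\partial_s+\De^h)q_s,u\ran+\lan q_s,b(u)\ran .
$$
Then $M(t)=\ell_t(\eta(t))-\ell_0(\eta(0))-\int_0^tV_s(\eta(s))ds$, $t\le t_*$, is a martingale.

\begin{lem}\label{lem:mart}
We have $\beta R\,X^N_{t_0}(\fa)=M(t_*)+o(\beta R)$ in $L^2$.
\end{lem}

\begin{proof}
The function $q$ and its derivatives are $O(e^{-c|Z|})$, so $\|V_s\|_{k,2}\le C\beta$. We have $DV_s(u)=(\partial_s+\De^h+Db(u)^{T})q_s$. Since $\cA U'=0$ and $h\le R^{-1}$,
$$
\|DV_s(u)\|_2\le C\beta\big(\|u-\bar u(s)\|_\infty+R^{-1}\big).
$$
Hence, if $\eta$ is good at time $s$ and $h\le r\le2$, then
\begin{equation}\label{eq:V}
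\|D(V_{s+r}\circ\Phi_r)(\eta)\|_2+\|DP_rV_{s+r}(\eta)\|_2=o(\beta)
\end{equation}
uniformly. For the second term we used Lemma \ref{lem:repl}(i). For all $\eta$ and $r\le2$, the left-hand side is at most $C\beta$ by Lemma \ref{lem:close}.

\emph{Step 1.} We replace $G_{0,n}$ by $\ell_{s_n}$. For $n<n_*$,
$$
G_{0,n}-\ell_{s_n}=(F\circ\Xi_{s_{n+1},t_*}-\ell_{s_{n+1}})\circ\Phi_\tau+\int_0^\tau V_{s_n+r}\circ\Phi_r\,dr .
$$
Suppose $s_{n+1}\le t_*-R$. By Proposition \ref{prop:stab}(iv) and \eqref{eq:V}, the gradient of this function at a good configuration is $o(\beta)$ in $\ell^2$. Also $\|\M G_{0,n}-G_{0,n}\|_{1,2}\preceq h^2\beta$, by Lemmas \ref{lem:close}, \ref{lem:repl}(ii) and Proposition \ref{prop:stab}(iii). Lemma \ref{lem:P} and Proposition \ref{prop:good} now give
$$
E\big[\mm_n[G_{0,n}-\ell_{s_n}]^2\big]=o(\beta^2).
$$
By Proposition \ref{prop:stab}(iii) with $k=1$, the remaining $O(R)$ indices contribute at most $C\beta^2R$ in total. By orthogonality, $\sum_n\mm_n[G_{0,n}-\ell_{s_n}]=o(\beta R)$ in $L^2$.

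\emph{Step 2.} Let $I_n=\int_{s_n}^{s_{n+1}}V_s(\eta(s))ds$. Then
$$
\sum_{n=0}^{n_*}\mm_n[\ell_{s_n}]=M(t_*)+\mm_0[\ell_0]+\sum_{n<n_*}\big(I_n-E[I_n|\mathcal F_n]\big),
$$
and $E[\mm_0[\ell_0]^2]\le C\beta^2$. By the Markov property, Schwarz's inequality and Lemma \ref{lem:P},
\begin{align*}
E[\Var(I_n|\mathcal F_n)]
&=2\int_{s_n}^{s_{n+1}}\!\!ds\int_0^{s_{n+1}-s}\!E\big[\operatorname{Cov}\big(V_s(\eta(s)),P_rV_{s+r}(\eta(s))\,\big|\,\mathcal F_n\big)\big]dr\\
&\le C\beta\int_{s_n}^{s_{n+1}}\!\!ds\int_0^{s_{n+1}-s}\!E\big[\|DP_rV_{s+r}(\eta(s))\|_2^2\big]^{1/2}dr .
\end{align*}
This is $O(\beta^2)$ for $n=0$. For $n\ge1$ it is $o(\beta^2)$ uniformly, by \eqref{eq:V} and Proposition \ref{prop:good}. Orthogonality and Lemma \ref{lem:exp} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g^i,q^i,M^i$ be associated with $(t_i,\fa_i)$, and stop $M^i$ at $R^2t_i$. The jumps of $M^i$ are bounded, while $\beta R\to\infty$. For $s\le R^2(t_i\wedge t_j)$, we have $d\lan M^i,M^j\ran_s=\mathcal C_s(\eta(s))ds$, where
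$$
\mathcal C_s(\eta)=h^{-2}\sum_{e=\{x,y\}}(q^i_s(x)-q^i_s(y))(q^j_s(x)-q^j_s(y))(\eta_x-\eta_y)^2+\sum_xq^i_s(x)q^j_s(x)c_x(\eta).
$$
Note that $|\mathcal C_s|_k\le C\beta^2$ and $\|\mathcal C_s\|_{1,2}\le C\beta$. For $s\ge2$, apply Lemmas \ref{lem:P} and \ref{lem:repl}(i) on $[s-1,s]$, and then Proposition \ref{prop:good}. We get, in $L^1$ and uniformly in $s$,
$$
\mathcal C_s(\eta(s))=\mathcal C_s(\Phi_1\eta(s-1))+o(\beta^2)=\mathcal C_s(\bar u(s))+o(\beta^2).
$$
The multilinear form of $(\eta_x-\eta_y)^2$ is $u_x+u_y-2u_xu_y$, and $|\nabla Z|=1$ in the tube. So $\mathcal C_s(\bar u(s))$ is a Riemann sum, and the coarea formula gives
$$
\beta^{-2}\mathcal C_{R^2t}(\bar u(R^2t))\to\sigma^2\|U'\|^4\int_{\Ga_t}g^ig^j\,dS_t ,
$$
with the right-hand side in the macroscopic variables. Hence, in $L^1$,
$$
(\beta R)^{-2}\lan M^i,M^j\ran_{R^2t}\to\sigma^2\|U'\|^4\int_0^{t\wedge t_i\wedge t_j}ds\int_{\Ga_s}g^ig^j\,dS_s .
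$$
Since $\|U'\|^2g^i(t_i)=\hat\fa_i$, the limit at $t=T$ is the covariance determined by \eqref{eq:mild}. Martingales whose jumps tend to $0$ uniformly, and whose brackets converge to continuous deterministic functions, converge in law to the corresponding Gaussian martingale (\cite{EK}, Theorem 7.1.4). Lemma \ref{lem:mart} now gives the convergence in law and that of the covariances.
\end{proof}

\subsection{Interpretation of Theorem \ref{thm:main}}

The limit depends on $\fa$ only through $\int\fa U'dz$. Thus, to first order and after testing, the density fluctuates like
$$
U\Big(\sqrt K\big(\dd(t,x)+N^{-d/2}K^{1/4}\psi(t,\pi_tx)\big)\Big).
$$
The layer keeps its shape and is displaced toward the sparse phase by $N^{-d/2}K^{1/4}\psi$. For $\fa=\fa(x)$ we have $\hat\fa=(\rho_+-\rho_-)\fa$. So the macroscopic density fluctuation is carried by $\Ga_t$, and it exceeds the usual size $N^{-d/2}$ by the factor $K^{1/4}$.

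For curves, $|A|^2=H^2$, and constants solve \eqref{eq:dual}. Taking $\fa=1$, we obtain the following.

\begin{cor}
Let $d=2$, and let $\mathcal N(t)$ be the number of particles in $\eta^N(t)$. In the sense of finite-dimensional distributions,
$$
\frac{\mathcal N(t)-E[\mathcal N(t)]}{NK^{1/4}}\longrightarrow(\rho_+-\rho_-)\,\sigma\,\mathbf B\Big(\int_0^t\operatorname{length}(\Ga_s)\,ds\Big),
$$
where $\mathbf B$ is a standard Brownian motion.
\end{cor}

\section{Absence of nonlinear fluctuation}\label{sec:7}

Take the rates of \cite{DFL}, \cite{FLS}. In terms of the spins $\mathsf s_p=2\eta_p-1$, they are
$$
c_0=1-\gamma_0\mathsf s_0(\mathsf s_{e_1}+\mathsf s_{-e_1})+\gamma_0^2\mathsf s_{e_1}\mathsf s_{-e_1},\qquad\tfrac12<\gamma_0<1 .
$$
Let $u_0^K(x)=v^K(x_1)$ be the stationary profile with two layers used in \cite{F24}. Since $f$ is odd around $1/2$, the interface is $\{x_1=0\}\cup\{x_1=1/2\}$. Condition \eqref{eq:init} holds with $\alpha=1/4$, by Section 2.4 of \cite{F24} and the equation for $v^K$. Here $A=0$, so on each component the limit is the stochastic heat equation. The constant $\sigma\|U'\|$ is the constant $c_*$ of \cite{F24}.

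By Theorem \ref{thm:main}, this limit holds at $K=N^{2d/7}$ for $d=2,3$, and at $K=N^{4/5}$ and beyond for $d=2$. A different deterministic centering can only shift it. Thus, in the plane, the cubic term obtained heuristically in Section 5 of \cite{F24} does not appear for the particle system. The reason can be seen in \eqref{eq:mod} below. A displacement changes $U(z)$ into $U(z+\theta)$, rather than $U(z)+\theta U'(z)$, and a constant displacement of a flat layer produces no force.

We do not treat $K\ge N$, where the error in Theorem \ref{thm:mean} is no longer small. In particular, the case $K=N^{2d/5}$ with $d\ge3$ is not covered.

\appendix
\section{Proof of Proposition \ref{prop:stab}}\label{app}

Write $\Res(u)=\De^hu+b(u)-\partial_tu$. For a smooth function $w$, Taylor's formula in $h$ gives
\begin{equation}\label{eq:cons}
\De^hw(x)+b_x(w)=\De w(x)+f(w(x))+h^2\mathcal T(w)(x).
\end{equation}
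Here $\mathcal T(w)(x)$ is an average of polynomials in the values of $\nabla^iw$, $i\le4$, at points within distance $Ch$ of $x$. The term of order $h$ vanishes by the reflection symmetry of $c_0$. For the same reason, $Db(w)^Tw'=f'(w)w'+O(h^2)$ if $w,w'$ are bounded in $C^2$.

By \eqref{eq:a}, $(\De-\partial_t)U(Z)+f(U(Z))=-R^{-2}aZU'(Z)$ in the tube. The term $U_1$ cancels this up to $O(R^{-3})$. Outside the tube all terms are $O(e^{-cR})$. Thus
\begin{equation}\label{eq:res}
\|\Res(\bar u)\|_\infty\le C(R^{-3}+h^2).
\end{equation}

\subsection{A damped linearized operator}

Fix a smooth radial function $\omega\ge0$, supported in the unit ball, with $0<\int\omega\le1/\sup U'$. For $v$ on $\La$, set $\omega*v(y)=h^d\sum_x\omega(y-x)v_x$ and
$$
\Pi_tv=\zeta\cdot(\omega*v)\circ\pi_t,\qquad\cL_tv=\De^hv+Db(\bar u(t))v-U'(Z)\,\Pi_tv .
$$

\begin{lem}\label{lem:damp}
The propagator of $\cL_t$ from time $s$ to time $t$ has norm at most $Ce^{-c(t-s)}$ on $\ell^1$ and on $\ell^\infty$.
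\end{lem}

\begin{proof}
First consider the flat problem in the variables $(z,y)\in\R\times\R^{d-1}$:
\begin{equation}\label{eq:flat}
\partial_tv=(\De_y-\cA)v-U'(z)\,(\omega*v)(0,y).
\end{equation}
Write $v=\mathsf a(t,y)U'(z)+v^\perp$ with $\mathsf Pv^\perp=0$. Then $\partial_tv^\perp=(\De_y-\cA)v^\perp$, so $v^\perp$ decays exponentially in $L^1$ and $L^\infty$ by \eqref{eq:gap}. Further,
$$
\partial_t\mathsf a=\De_y\mathsf a-\omega_1*\mathsf a-(\omega*v^\perp)(0,\cdot),\qquad\omega_1(y)=\int\omega(z,y)U'(z)dz .
$$
The mass $\mu$ of $\omega_1$ is in $(0,1]$, and $\omega_1$ is even. Hence $|\xi|^2+\hat\omega_1(\xi)\ge\mu+|\xi|^2/2$. For $t\ge1$, the $H^d$-norm of $e^{-t(|\xi|^2+\hat\omega_1)}$ is therefore at most $Ce^{-ct}$, and so is the $L^1$-norm of its inverse Fourier transform. Thus \eqref{eq:flat} is exponentially stable in $L^1$ and $L^\infty$. The same is true of $\partial_tv=(\De+f'(\rho_\pm))v$.

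The operators $\cL_t-\De^h$ are uniformly bounded on $\ell^1$ and $\ell^\infty$. So it is enough to find $\tau_0>1$ such that, for large $N$, all propagators over time $\tau_0$ have norm at most $1/2$. Suppose this fails on $\ell^\infty$. Then, along a subsequence, there are solutions with $\|v(s_N)\|_\infty\le1$ and $|v_{x_N}(s_N+\tau_0)|>1/2$. Translate $(s_N,x_N)$ to the origin. By Duhamel's formula and \eqref{eq:hk}, the solutions are bounded by $e^{Ct}$ and are asymptotically equicontinuous on compact subsets of $(0,\tau_0]\times\R^d$.

Along a further subsequence, either $Z(s_N,x_N)\to\pm\infty$, or $Z$ converges locally uniformly to a time-independent affine function with unit gradient. The solutions converge locally uniformly to a bounded solution of one of the above equations. At time $1$ the limit is bounded independently of $\tau_0$. For large $\tau_0$ this contradicts the exponential stability.

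For $\ell^1$, apply the same argument to the adjoint equation on $\ell^\infty$. Its nonlocal term passes to the limit because $U'$ decays exponentially.
\end{proof}

\subsection{Modulation of the layer}

Fix the initial time $s$. Given a path $v(t)$, $t\ge s$, of functions on $\La$, solve
$$
(D_t-\De_{\Ga_t})\vartheta=\omega*v(t)\quad\text{on }\Ga_t,\qquad\vartheta(s)=0,
$$
and set $\theta=\theta[v]=\zeta\cdot\vartheta\circ\pi_t$. We will write solutions of \eqref{eq:flow} in the form
$$
\mathcal W[v]=w_\theta+v,\qquad w_\theta=U(Z+\theta)+R^{-2}a\,U_1(Z).
$$

We first estimate $\theta$. Identify $\Ga_t$ with $\Ga_0$ by the normal flow, and let ${\rm dist}$ be the geodesic distance on $\Ga_0$. Before the stretching, the equation for $\vartheta$ is uniformly parabolic on a compact manifold, with fixed smooth coefficients. We use the Gaussian upper bound for its fundamental solution and the local derivative estimates; see \cite{LSU}, Chapter IV. We apply the latter on parabolic cylinders of radius $c\sqrt{1+t-r}$, up to the initial time if $t-r\le1$. They show that the solution of the homogeneous equation which equals $\omega(\cdot-x')$ at time $r$ has its $i$th derivatives at $(t,y)$ bounded by $C(1+t-r)^{-i/2}k(t,y;r,x')$, where
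$$
k(t,y;r,x')=1_{\{|Z(r,x')|\le1\}}(1+t-r)^{-(d-1)/2}\exp\Big\{-\frac{c\,{\rm dist}(y,\pi_rx')}{\sqrt{1+t-r}}\Big\}.
$$
For $j=0,1,2$ and $x$ in the tube, set
$$
\Theta_j(t,x)=\int_s^t(1+t-r)^{-j/2}\,h^d\sum_{x'}k(t,\pi_tx;r,x')\,|v_{x'}(r)|\,dr,
$$
and set $\Theta_j=0$ outside the tube. Note that $R^{-1}\Theta_j\le C\Theta_{j+1}$ for $j=0,1$. We obtain
\begin{equation}\label{eq:theta}
\begin{aligned}
&|\nabla^i\theta(t,x'')|\le C\Theta_{i\wedge2}(t,x),\qquad i\le4,\ |x''-x|\le1,\\
&|(\partial_t-\De)\theta-\Pi_tv|+|\nabla Z\cdot\nabla\theta|\le C(1+|Z|)(R^{-1}\Theta_2+R^{-2}\Theta_0).
\end{aligned}
\end{equation}
For the second line, note that $(\partial_t-\De)(\vartheta\circ\pi_t)$ and $((D_t-\De_{\Ga_t})\vartheta)\circ\pi_t$ agree on $\Ga_t$. They differ by at most $C|Z|(R^{-1}|\nabla^2\vartheta|+R^{-2}|\nabla\vartheta|)$ in the tube. Also $\nabla Z\cdot\nabla(\vartheta\circ\pi_t)=0$, and the derivatives of $\zeta$ are supported in $\{|Z|\ge cR\}$.

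For $p=1,\infty$, set
$$
\tn v_{p,t}=\sup_{s\le r\le t}\|v(r)\|_p+\int_s^t\|v(r)\|_p\,dr .
$$
Write $\|w\|_{(\infty)}=\|w\|_\infty$ and $\|w\|_{(1)}=\|e^{-c|Z|}w\|_1$, with any fixed $c>0$. Summing the kernel over $x'$ or over $x$ gives $\|\Pi_tv\|_{(p)}\le C\|v\|_p$ and
$$
\|\Theta_j(t)\|_{(p)}\le C\int_s^t(1+t-r)^{-j/2}\|v(r)\|_p\,dr .
$$
Since $t\le T_1R^2$, Young's inequality yields
\begin{equation}\label{eq:young}
\begin{aligned}
&\|\Theta_0(t)\|_{(p)}\le C\tn v_{p,t},\qquad\int_s^t\|\Theta_1\|_{(p)}^2dr\le C\log R\,\tn v_{p,t}^2,\\
&\int_s^t\|\Theta_2\|_{(p)}dr\le C\log R\,\tn v_{p,t}.
\end{aligned}
\end{equation}

By \eqref{eq:cons} and a direct computation, for every path $v$,
\begin{equation}\label{eq:mod}
\begin{aligned}
\Res(\mathcal W[v])={}&\Res(\bar u)+(\De^h-\partial_t)v+b(w_\theta+v)-b(w_\theta)-U'(Z+\theta)(\partial_t-\De)\theta\\
&+U''(Z+\theta)\big(|\nabla\theta|^2+2\nabla Z\cdot\nabla\theta\big)+\mathcal S(\theta)-\mathcal S(0),
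\end{aligned}
\end{equation}
where
$$
\mathcal S(\theta)=-R^{-2}aZU'(Z+\theta)+f(w_\theta)-f(U(Z+\theta))+h^2\mathcal T(w_\theta).
$$
This is an average of smooth functions of finitely many values of $\nabla^i\theta$, $i\le4$. Since $h\le R^{-1}$, all derivatives of these functions are $O(R^{-2}e^{-c|Z|})$ on bounded sets. Separating the part linear in $v$, we rewrite \eqref{eq:mod} as
\begin{equation}\label{eq:mod2}
\Res(\mathcal W[v])=\Res(\bar u)+\cL_tv-\partial_tv+\cQ_1v+\cQ_2[v],
\end{equation}
where $\cQ_1$ is linear, and $\cQ_2$ and its derivative vanish at $v=0$. By \eqref{eq:theta},
\begin{equation}\label{eq:Q1}
|\cQ_1v|\le Ce^{-c|Z|}(R^{-1}\Theta_2+R^{-2}\Theta_0).
\end{equation}

Suppose $\tn v_{\infty,t}\le1$. Set $\hat v_x=\max_{B_x}|v|$ and $Y=\hat v+|\Pi_tv|+R^{-1}\Theta_2+R^{-2}\Theta_0$. We mark by primes the same quantities for a second path $v'$. Differentiate \eqref{eq:mod} in the direction $v'$, subtract the value at $v=0$, and use Taylor's formula with integral remainder. This writes $\cQ_2'[v]v'$ as a sum of products of the linear quantities estimated in \eqref{eq:theta}, of $\Pi_tv,\Pi_tv'$ and of values of $v,v'$, with smooth coefficients. Term by term,
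\begin{equation}\label{eq:Q2}
|\cQ_2'[v]v'|\le C\hat v\hat v'+Ce^{-c|Z|}\big(\Theta_1\Theta_1'+\Theta_1^2\Theta_0'+\Theta_0Y'+Y\Theta_0'\big).
\end{equation}
We estimate the unprimed factors in $\ell^\infty$ and use \eqref{eq:young}. This gives
\begin{equation}\label{eq:Q2int}
\int_s^t\|\cQ_2'[v]v'\|_p\,dr\le C\log R\ \tn v_{\infty,t}\,\tn{v'}_{p,t}.
\end{equation}

\begin{lem}\label{lem:lin}
If $\partial_tv=\cL_tv+\cQ_1v+\mathcal G$, then $\tn v_{p,t}\le C\big(\|v(s)\|_p+\int_s^t\|\mathcal G\|_p\,dr\big)$ for $p=1,\infty$.
\end{lem}

\begin{proof}
By Duhamel's formula, Lemma \ref{lem:damp}, \eqref{eq:Q1} and \eqref{eq:young},
$$
\tn v_{p,t}\le C\Big(\|v(s)\|_p+\int_s^t\|\mathcal G\|_p\,dr+\frac{\log R}R\tn v_{p,t}+\frac1{R^2}\int_s^t\tn v_{p,r}\,dr\Big).
$$
Absorb the third term and apply Gronwall's lemma, noting that $t\le T_1R^2$.
\end{proof}

\subsection{Proof of (i), (ii) and (iii)}

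To treat all derivatives at once, we regard the solution as a path with values in the Banach algebra $\mathbb A=C^{k-1}(Q)$, equipped with
$$
|G|_{\mathbb A}=|G|_0+\sum_{j=1}^{k-1}\frac{\lambda^j}{j!}\sum_{x_1,\dots,x_j}m_G(x_1,\dots,x_j),\qquad\lambda=c_k\e .
$$
We choose $c_k>0$ so small that $|(\Xi_{s,s})_y-\bar u_y(s)|_{\mathbb A}\le3\e$. Note that $|G|_{k-1}\preceq|G|_{\mathbb A}$, and that the two norms agree if $k=1$.

The above estimates remain valid for $\mathbb A$-valued $v$, and for $v'$ with values in $\mathbb A$ or in $\ell^1(\La;\mathbb A)$. For the linear estimates, this is because they only use sums of absolute values of kernels. For \eqref{eq:Q2}, we use the submultiplicativity of the norm and Fa\`a di Bruno's formula. The latter shows that a smooth function of finitely many elements of norm at most $C$ has its norm bounded by a multiple of its $C^{k-1}$-norm on a bounded set, uniformly in $\lambda$.

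Let $u(t)=\Xi_{s,t}$, and define $v$ by $u=\mathcal W[v]$. This is a Volterra equation with a globally Lipschitz nonlinearity. It has a unique solution, smooth in the parameter in $Q$, and $v(s)=u(s)-\bar u(s)$. Since $\Res(u)=0$, we can apply Lemma \ref{lem:lin} to \eqref{eq:mod2}. By \eqref{eq:res}, \eqref{eq:Q2int} and $\cQ_2[v]=\int_0^1\cQ_2'[rv]v\,dr$, we have
$$
\tn v_{\infty,t}\le C\big(\|v(s)\|_\infty+R^{-1}+h^2R^2\big)+C\log R\ \tn v_{\infty,t}^2
$$
as long as $\tn v_{\infty,t}\le1$. The first term is $O(\e)$, and $\e\log R\to0$. By continuity in $t$,
\begin{equation}\label{eq:vsmall}
\|u(t)-\bar u(t)\|_\infty\le C\tn v_{\infty,t}\le C\big(\|v(s)\|_\infty+R^{-1}+h^2R^2\big)\le C\e
\end{equation}
for all $t\le T_1R^2$. The same argument for a real-valued solution proves (i).

Let $J(t,s)$ be the propagator of $\De^h+Db(u(t))$. Its entries are in $\mathbb A$. For a solution $w$ of this linear equation, define $v'$ by the Volterra equation
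$$
w=\mathcal W'[v]v'=U'(Z+\theta[v])\,\theta[v']+v' .
$$
Differentiating the identity \eqref{eq:mod2} in the direction $v'$, we find
\begin{equation}\label{eq:vprime}
\partial_tv'=\cL_tv'+\cQ_1v'+\cQ_2'[v]v',\qquad v'(s)=w(s).
\end{equation}
By Lemma \ref{lem:lin}, \eqref{eq:Q2int} and \eqref{eq:vsmall},
\begin{equation}\label{eq:w}
\|w(t)\|_p\le C\tn{v'}_{p,t}\le C\|w(s)\|_p,\qquad p=1,\infty .
\end{equation}
With $p=1$ and $w_y=J_{yx}$, this gives $\sum_y|J_{yx}|_{\mathbb A}\le C$. With $p=\infty$ and $\mathbf w_y=(J_{yx})_x\in\ell^1(\La;\mathbb A)$, it gives $\sum_x|J_{yx}|_{\mathbb A}\le C$. Now $\partial_x(\Xi_{s,t})_y$ is $J_{yx}$ times the factor $\chi'$ from the truncation, which is bounded in $\mathbb A$. This proves (ii).

The path $\mathbf w$ also satisfies
$$
\partial_t\mathbf w=\cL_t\mathbf w+\big(Db(u)-Db(\bar u)\big)\mathbf w+U'(Z)\Pi_t\mathbf w,\qquad\|\mathbf w(s)\|_1=N^d=\beta^2R .
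$$
The second operator has norm $O(\e)$ on $\ell^1$. The last term has $\ell^1$-norm at most $C\beta^2$, because $\|\mathbf w\|_\infty\le C$. Lemma \ref{lem:damp} gives
$$
\sum_{x,y}|J_{yx}(t,s)|_{\mathbb A}\le C\beta^2(1+Re^{-c(t-s)}).
$$
Since $F$ is linear with bounded coefficients, this is the bound on $\|\cdot\|_{k,1}$ in (iii). The other bound follows from (ii) and $\|\cdot\|_{k,2}^2\le\|\cdot\|_{k,1}\|\cdot\|_{k,\infty}$.

\subsection{Proof of (iv)}

Let $\fa^N=DF$. For an initial value in $\mathcal U_s$, we have $D(F\circ\Xi_{s,t_*})=J(t_*,s)^T\fa^N$, where $J$ is now real. If $s\le t_*-R$, this vector and $q_s$ have $\ell^1$-norms at most $C\beta^2$, by (iii) with $k=1$. So it is enough to prove that, uniformly,
\begin{equation}\label{eq:goal}
\|J(t_*,s)^T\fa^N-q_s\|_\infty\to0 .
\end{equation}

\emph{Step 1.} Let $\bar J$ be the propagator of $\De^h+Db(\bar u)$. It corresponds to \eqref{eq:vprime} with $v=0$, and so it satisfies \eqref{eq:w}. Apply Lemma \ref{lem:lin} to the difference of the two equations \eqref{eq:vprime}. By \eqref{eq:Q2int} and \eqref{eq:vsmall}, we get $\|J-\bar J\|_{\ell^1\to\ell^1}\le C\e\log R\to0$. Thus we may replace $J$ by $\bar J$ in \eqref{eq:goal}.

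\emph{Step 2.} We show that $q$ is close to a solution of the adjoint equation. In the macroscopic variables, with $\partial_n=\nabla\dd\cdot\nabla$, we have $\partial_n\tilde g=-\tilde g\De\dd$. Hence, on $\Ga_s$,
$$
\partial_n\tilde g=-Hg,\qquad\partial_n^2\tilde g=(H^2+|A|^2)g,\qquad\partial_s\tilde g=D_sg-H^2g .
$$
Since $\De=\De_{\Ga_s}+H\partial_n+\partial_n^2$ there, \eqref{eq:dual} says that $(\partial_s+\De)\tilde g=0$ on $\Ga_s$. After the stretching, we therefore have $(\partial_s+\De)\tilde g=O(R^{-3}|Z|)$. By \eqref{eq:a}, we also have $\tilde g(\partial_s+\De)Z+2\nabla\tilde g\cdot\nabla Z=R^{-2}a\tilde gZ$. It follows that
$$
(\partial_s+\De+f'(\bar u))q=R^{-2}\zeta a\tilde g\,w_2(Z)+O(R^{-3}),\qquad w_2=zU''+f''(U)U'U_1 .
$$
Differentiating $\cA U'=0$ gives $\cA U''=f''(U)(U')^2$. Therefore
$$
\int w_2U'dz=\int zU''U'dz+\int U''\cA U_1\,dz=0,
$$
and $\cA U_2=w_2$ has an exponentially decaying solution. Set $\tilde q=q+R^{-2}\zeta a\tilde g\,U_2(Z)$. Then
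$$
\|(\partial_s+\De^h+Db(\bar u)^T)\tilde q\|_\infty\le C(R^{-3}+h^2).
$$
Since $\bar J^T$ is bounded on $\ell^\infty$, we get $\|\bar J(t_*,s)^T\tilde q_{t_*}-q_s\|_\infty\le C(R^{-1}+h^2R^2)$.

\emph{Step 3.} It remains to consider $e^N=\fa^N-\tilde q_{t_*}$. Fix $\tau_1>1$, and apply the compactness argument of Lemma \ref{lem:damp} to $\bar J(t_*,t_*-r)^Te^N$, $0\le r\le\tau_1$. Far from the interface, the limits solve $\partial_rw=(\De+f'(\rho_\pm))w$. Near a macroscopic point $y_0\in\Ga_{t_0}$, they solve $\partial_rw=(\De_y-\cA)w$. In the latter case the initial values converge locally uniformly and boundedly to
$$
\fa(z,y_0)-g(t_0,y_0)U'(z)=(1-\mathsf P)\fa(\cdot,y_0)(z).
$$
By \eqref{eq:gap}, $\limsup_N\|\bar J(t_*,t_*-\tau_1)^Te^N\|_\infty\le Ce^{-c\tau_1}$. Since $\bar J^T$ is bounded on $\ell^\infty$, the same bound holds for $\limsup_N\sup_{s\le t_*-R}\|\bar J(t_*,s)^Te^N\|_\infty$. Letting $\tau_1\to\infty$, we obtain \eqref{eq:goal}. \qed

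\begin{thebibliography}{99}
\small
\bibitem{AS} S. Aida and D. Stroock, Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities, Math. Res. Lett. 1 (1994), 75--86.
\bibitem{BE} D. Bakry and M. \'Emery, Diffusions hypercontractives, Lecture Notes in Math. 1123, Springer, 1985, 177--206.
\bibitem{Bo} L. Bonaventura, Interface dynamics in an interacting spin system, Nonlinear Anal. 25 (1995), 799--819.
\bibitem{CST} J.-F. Chassagneux, L. Szpruch and A. Tse, Weak quantitative propagation of chaos via differential calculus on the space of measures, arXiv:1901.02556.
\bibitem{CCR} J.-R. Chazottes, P. Collet and F. Redig, Coupling, concentration inequalities and stochastic dynamics, arXiv:0708.2152.
\bibitem{DFL} A. De Masi, P. A. Ferrari and J. L. Lebowitz, Reaction-diffusion equations for interacting particle systems, J. Stat. Phys. 44 (1986), 589--644.
\bibitem{DP} A. De Masi and E. Presutti, Mathematical Methods for Hydrodynamic Limits, Lecture Notes in Math. 1501, Springer, 1991.
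\bibitem{dMS} P. de Mottoni and M. Schatzman, Geometrical evolution of developed interfaces, Trans. Amer. Math. Soc. 347 (1995), 1533--1589.
\bibitem{RW} B. de Rijk and J. van Winden, Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations, arXiv:2601.05832.
\bibitem{Du} M. Duerinckx, On the size of chaos via Glauber calculus in the classical mean-field dynamics, arXiv:1912.01366.
\bibitem{EK} S. N. Ethier and T. G. Kurtz, Markov Processes: Characterization and Convergence, Wiley, 1986.
\bibitem{F95} T. Funaki, The scaling limit for a stochastic PDE and the separation of phases, Probab. Theory Relat. Fields 102 (1995), 221--288.
\bibitem{F99} T. Funaki, Singular limit for stochastic reaction-diffusion equation and generation of random interfaces, Acta Math. Sin. 15 (1999), 407--438.
\bibitem{F24} T. Funaki, Stochastic PDE approach to fluctuating interfaces, arXiv:2412.00708.
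\bibitem{FLS} T. Funaki, C. Landim and S. Sethuraman, Linear fluctuation of interfaces in Glauber-Kawasaki dynamics, arXiv:2412.04015.
\bibitem{FT} T. Funaki and K. Tsunoda, Motion by mean curvature from Glauber-Kawasaki dynamics, arXiv:1812.10182.
\bibitem{He} D. Henry, Geometric Theory of Semilinear Parabolic Equations, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{JM} M. Jara and O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.
\bibitem{JT} B. Jourdain and A. Tse, Central limit theorem over non-linear functionals of empirical measures with applications to the mean-field fluctuation of interacting particle systems, arXiv:2002.01458.
\bibitem{Ka} T. Kapitula, Multidimensional stability of planar travelling waves, Trans. Amer. Math. Soc. 349 (1997), 257--269.
\bibitem{KS} M. A. Katsoulakis and P. E. Souganidis, Interacting particle systems and generalized evolution of fronts, Arch. Rational Mech. Anal. 127 (1994), 133--157.
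\bibitem{KO} K. Kawasaki and T. Ohta, Kinetic drumhead model of interface I, Prog. Theor. Phys. 67 (1982), 147--163.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, Linear and Quasilinear Equations of Parabolic Type, Amer. Math. Soc., 1968.
\bibitem{LS} C. Landim and S. Sethuraman, Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.
\bibitem{Li} T. M. Liggett, Interacting Particle Systems, Springer, 1985.
\bibitem{We} H. Weber, On the short time asymptotic of the stochastic Allen-Cahn equation, Ann. Inst. H. Poincar\'e Probab. Statist. 46 (2010), 965--975.
\bibitem{WZ} Z. Wu and A. Zhang, Mean curvature flow with thermal fluctuations in dimensions two and higher, arXiv:2611.13703.
\end{thebibliography}

\end{document}
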